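\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\E}{{\mathbf E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\tcal}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\avg}{\operatorname{avg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Interacting random polynomials]
{Interacting random polynomials of high degree and their universal
scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

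\begin{document}

\begin{abstract}
We study the Gibbs measures with action $\int P(|s|^2)$ on the spaces
$H^0(M,L^N)$ of holomorphic sections of powers of a positive line bundle,
with no smallness assumption on the interaction. If the polynomial $P$ has
nonnegative coefficients, the random section has a scaling limit that
depends only on $P$ and $\dim M$. The limiting zero set determines $P$ up
to a change of scale, so these are new universality classes. The zeros
obey a central limit theorem with a universal variance. For arbitrary $P$
of degree $q$ with positive leading coefficient, the sup norm is
asymptotic to an explicit multiple of $(\log N)^{1/2q}$, and on a Riemann
surface the zeros have no long-range positional order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Gibbs measure on a finite dimensional vector space is a probability
measure of the form $Z^{-1}e^{-S(s)}ds$. If the action $S$ is quadratic,
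the measure is Gaussian and is determined by its covariance. For
holomorphic sections of a positive line bundle this covariance is the
Bergman-Szeg\"o kernel, and the fine theory of random zeros is built on
that fact.

Shiffman and Zelditch \cite[\S 1]{SZ2} asked what becomes of their
estimates for random sections when $S$ contains an interaction term, as in
quantum field theory. We answer this question for holomorphic sections.
Our main results go further and determine the scaling limit of the
interacting section and the fluctuations of its zeros.

Let $(L,h)$ be a positive hermitian line bundle over a compact connected
complex manifold $M$ of dimension $m$, and let $\omega=\frac i2\Theta_h$.
Put
$$\hcal_N=H^0(M,L^N),\qquad d_N=\dim\hcal_N,\qquad
dv_N=\frac{N^m}{\pi^m\,m!}\,\omega^m ,$$
so that $v_N(M)\sim d_N$. Fix a real polynomial
$P(t)=\beta_1t+\cdots+\beta_qt^q$ with $\beta_q>0$. We let $s_N$ be a
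random element of $\hcal_N$ with law
\begin{equation}\label{gibbs}
d\mu_N(s)=\frac1{Z_N}\,e^{-S_N(s)}\,ds,\qquad
S_N(s)=\int_MP(|s|^2)\,dv_N .
\end{equation}
With this normalization every term of the action is of order one per
degree of freedom. We distinguish two classes.
\medskip

\noindent{\it I. Convex ensembles: all $\beta_j\ge0$.} These include:
\begin{enumerate}
\item[i)] The Gaussian ensemble, $q=1$.
\item[ii)] The action $\int(|\nabla s|^2+|s|^2+\beta|s|^4)$ suggested in
\cite{SZ2}. The gradient term is a multiple of $N\int|s|^2$ for
holomorphic $s$. After rescaling $s$, this is the case $q=2$, and the
effective coupling is $\beta_2/\beta_1^2$.\footnote{The quartic term is
printed in \cite{SZ2} as the fourth power of the $\lcal^2$ norm, which
would only multiply a Gaussian section by a random scalar. We use the
local interaction, as in \cite{FZ1}.}
\item[iii)] The pure powers $P(t)=t^q$. Up to a random scalar, $s_N$ is
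then uniformly distributed in the $\lcal^{2q}$ unit ball of $\hcal_N$.
\end{enumerate}
\medskip

\noindent{\it II. General ensembles: no condition on
$\beta_1,\dots,\beta_{q-1}$.} The main example is $q=2$, $\beta_1<0$. This
is the Ginzburg-Landau model of a superconductor in the lowest Landau
level, and $\beta_1\to-\infty$ is its low temperature limit.
\medskip

A {\it normal chart\/} at $x\in M$ consists of holomorphic coordinates
centered at $x$ and a holomorphic frame $e$ of $L$ with
$|e(z)|^2=\exp(-|z|^2+O(|z|^3))$. We take these charts from a family with
uniform bounds. For $s=fe^N$, the rescaled section is
$$s^x(z)=f(z/\sqrt N)\,e^{-|z|^2/2}.$$
Its limits lie in the space $\fcal$ of functions $F(z)e^{-|z|^2/2}$ with
$F$ entire on $\C^m$, which we give the topology of uniform convergence on
balls. The Heisenberg group acts on $\fcal$ by the phases $e^{i\theta}$
and the magnetic translations
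$$(U_as)(z)=e^{i\Im(z\cdot\bar a)}s(z-a).$$

\begin{theo}\label{universal}
For each convex ensemble there is a probability measure $\mu_P$ on
$\fcal$, depending only on $P$ and $m$, with the following properties.
\begin{enumerate}
\item[a)] For every $(M,L,h)$ and every sequence $x_N\in M$, the law of
$s_N^{x_N}$ converges to $\mu_P$. The rescaled zero divisors converge in
law as well.
\item[b)] $\mu_P$ is invariant under the Heisenberg group and under
$U(m)$.
\item[c)] The zero divisor has the same law under $\mu_P$ and
$\mu_{\tilde P}$ only if $\tilde P(t)=P(ct)$ for some $c>0$.
\end{enumerate}
\end{theo}

Universality in the Gaussian case is due to Bleher, Shiffman and Zelditch
\cite{BSZ}. Tao and Vu \cite{TV} showed, for the classical families of
polynomials in one variable, that independent non-Gaussian coefficients
give the Gaussian limit again. By (c), every interaction gives a different
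limit. The measures (\ref{gibbs}) were studied on $\C{\mathbb P}^1$ by
Feng and Zelditch \cite{FZ1}, who proved that the macroscopic distribution
of zeros satisfies the same large deviation principle as in the Gaussian
case. We know of no earlier convergence theorem for them at the scale
$N^{-1/2}$, where the interaction is felt.

The second theorem concerns fluctuations of the zero divisor $Z_{s_N}$.

\begin{theo}\label{clt}
For each convex ensemble, the integral
$$\sigma_P^2=\int_{\C^m}\Cov_{\mu_P}\big(\log|s(0)|,\log|s(z)|\big)\,
\frac{d^{2m}z}{\pi^m}$$
converges absolutely, and $\sigma_P^2\ge\frac1{4q}$. Let $\phi$ be a
smooth real $(m-1,m-1)$-form on $M$, and write
$\frac i\pi\partial\bar\partial\phi=\psi\,dv_1$. Then
$$N^{m/2}\left(\int_{Z_{s_N}}\phi-\E\int_{Z_{s_N}}\phi\right)$$
converges, in law and with all moments, to a centered normal variable of
variance $\sigma_P^2\int_M\psi^2dv_1$.
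\end{theo}

For $q=1$ one has $\sigma_P^2=\zeta(m+2)/4$, and the result is that of
Sodin-Tsirelson \cite{ST} and Shiffman-Zelditch \cite{SZ3}; see \cite{G}
for common zeros of several Gaussian sections. The Gaussian proofs expand
in Wiener chaos, which is not available here.

The remaining results hold for all the ensembles. We write $\|\cdot\|_p$
for the $\lcal^p$ norm with respect to the volume form of total mass one.

\begin{theo}\label{norms}
For every ensemble,
\begin{equation}\label{sup}
\frac{\|s_N\|_\infty^{2q}}{\log N}\ \longrightarrow\
\frac{m\,q^m}{\beta_q}\qquad\mbox{in probability}.
\end{equation}
There are $C,c>0$ such that for $2q\le p<\infty$, $r>0$ and large $N$,
\begin{equation}\label{lp}
\mu_N\left\{\|s\|_p>Cp^{1/2q}+r\right\}\le
\exp\left(-c\,r^{2q}N^{2qm/p}\right).
\end{equation}
Moreover $\|s_N\|_\infty/\|s_N\|_2=O((\log N)^{1/2q})$ almost surely. In
the convex ensembles, $\|s_N\|_p^p\to\E_{\mu_P}|s(0)|^p$ in probability
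for $1\le p<\infty$.
\end{theo}

For $q=1$ this recovers the bounds of \cite[Theorems 1.1 and 1.3]{SZ2} and
the sharp constant of \cite{FZ2}. A quartic interaction lowers
$\sqrt{\log N}$ to $(\log N)^{1/4}$.

In the Ginzburg-Landau model, Abrikosov \cite{A} found that the energy
favors a lattice of zeros. Our last theorem shows that on a Riemann
surface no positional order of this kind is present at any positive
temperature.

\begin{theo}\label{nocrystal}
Let $m=1$. For every ensemble and every sequence $x_N\in M$, the laws of
$s_N^{x_N}$ are tight. Each limit point $\mu$ is invariant under the
Heisenberg group, and has the following properties.
\begin{enumerate}
\item[a)] $\E\,s(z)\overline{s(w)}$ is a constant multiple of
$e^{z\bar w-|z|^2/2-|w|^2/2}$.
\item[b)] The zeros have constant intensity $1/\pi$. The number of zeros
in a disc of radius $R\ge1$ has variance $O(R)$.
\item[c)] There are no Bragg peaks: if $A\in\lcal^2(\mu)$ is a function of
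$|s|$, if $k\in\R^2\setminus\{0\}$, and if $A\circ U_a=e^{ik\cdot a}A$ for
all $a$, then $A=0$.
\end{enumerate}
\end{theo}

Part (c) excludes, for instance, a lattice with a uniformly random shift.
The destruction of long-range order in the vortex lattice by thermal
fluctuations has long been discussed by physicists; see Moore \cite{Mo}.

We now describe the proofs and the ideas they borrow. Integration by parts
along Toeplitz operators gives local exponential moments, which play the
part of Ruelle's superstability bounds \cite{R}. It follows that every
scaling limit is a Gibbs state on $\fcal$. To compare two Gibbs states, we
run their Langevin diffusions with the same noise, as Funaki and Spohn
\cite{FS} did for interface models.

Two difficulties arise. The nonlinear drift is nonlocal, since it contains
the Bergman projection, and the convexity of the interaction degenerates
at the zeros of $s$. We handle both by dividing by $s$ in the holomorphic
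category (Lemma \ref{division}) and applying H\"older's inequality with
exponent close to $1$. Theorem \ref{nocrystal} is proved by an argument of
Mermin-Wagner type \cite{Me,FP}, with Toeplitz flows in place of slowly
varying translations. No information about the minima or critical points
of $S_N$ is needed.

Two problems are left open. We do not know whether the scaling limit is
unique in the non-convex ensembles. In particular, Theorem
\ref{nocrystal} does not exclude orientational order for $m=1$, or
crystals for $m\ge2$. In the convex ensembles we show that correlations
decay faster than any power, but we do not prove exponential decay.

\section{Notation and background}

\subsection{Bergman-Szeg\"o kernels}

We give $\hcal_N$ the inner product defined by $dv_N$. Let $\Pi$ be the
orthogonal projection onto $\hcal_N$ and $K_N(x,y)$ its kernel. After
choosing a unit vector in the fiber over $y$, we obtain the {\it coherent
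state\/} $K_y=K_N(\cdot,y)$, with $\langle s,K_y\rangle=s(y)$. Let $\rho$
be $\sqrt N$ times the Riemannian distance, and let $B(x,r)$ denote balls
for $\rho$. We use three known facts, which are collected in
\cite[\S 2.2]{SZ2}; see also \cite{SZ1}.
\begin{enumerate}
\item[(K1)] $K_N(x,x)=1+O(1/N)$.
\item[(K2)] $|K_N(x,y)|\le Ce^{-\la\rho(x,y)}$ for some $\la>0$.
\item[(K3)] If $y$ has coordinates $w/\sqrt N$ in a normal chart at $x$,
and the unit vector is $e^N/|e^N|$, then
$$(K_y)^x(z)\ \longrightarrow\ K(z,w):=e^{z\cdot\bar w-|z|^2/2-|w|^2/2},$$
uniformly in $x$ and locally uniformly in $z,w$.
\end{enumerate}

The {\it flat model\/} consists of $\C^m$ with the Euclidean distance
$\rho$, the measure $dv=\pi^{-m}d^{2m}z$, the space $\fcal$, and the
operator $\Pi$ with kernel $K$. Here $\Pi s=s$ for all $s\in\fcal$ of
polynomial growth. Many arguments apply both to $M$ and to the flat model,
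and we then drop the subscript $N$. Constants never depend on $N$ or on
the points involved. Estimates on $M$ are asserted for $N$ beyond a
threshold, which may depend on the same parameters as the constants.

In both settings $v(B(x,r))\le Cr^{2m}$. Together with the sub-mean value
inequality, this gives
\begin{equation}\label{submean}
\int e^{-\ep\rho(x,\cdot)}dv\le C\ep^{-2m},\qquad
|s(x)|^p\le C_p\int_{B(x,1)}|s|^p\,dv .
\end{equation}

For a real function $\chi$, let $T_\chi s=\Pi(\chi s)$ be the Toeplitz
operator. We call $\chi$ an {\it $\ep$-weight\/} if $0<\chi\le1$ and
$\log\chi$ is $\ep$-Lipschitz for $\rho$, where always
$\ep\le\min(1,\la/4)$. For such $\chi$ we have
$|\chi(x)-\chi(y)|\le\ep\rho e^{\ep\rho}\min(\chi(x),\chi(y))$, with
$\rho=\rho(x,y)$. If $\Pi s=s$, it follows from (K2) that
\begin{equation}\label{comm}
|T_\chi s-\chi s|(x)\le C\ep\int e^{-\la\rho(x,y)/2}
\min(\chi(x),\chi(y))\,|s(y)|\,dv(y).
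\end{equation}

\subsection{Exponential moments}

We write
$$V(s)=P(|s|^2),\qquad g(s)=P'(|s|^2)\,s ,$$
so that the derivative of $V$ at $s$ in the direction $u$ is
$2\Re\,g(s)\bar u$. All our moment bounds come from the next lemma, which
holds for every ensemble.

\begin{lem}\label{expmoment}
For each $0<\theta<1$ there are $\ep,C>0$ such that every $\ep$-weight
$\chi$ on $M$ satisfies
$$\E_{\mu_N}\exp\left(\theta\beta_q\int\chi|s|^{2q}dv\right)\le
\exp\left(C\int\chi\,dv\right).$$
\end{lem}

\begin{proof}
Let $Q=\theta\beta_q\int\chi|s|^{2q}dv$, and let $\E'$ denote expectation
for the probability measure proportional to $e^{Q-S_N}ds$. Jensen's
inequality gives $1/\E e^Q=\E'e^{-Q}\ge e^{-\E'Q}$. So it suffices to
prove $\E'Q\le C\int\chi\,dv$.

The vector field $s\mapsto T_\chi s$ on $\hcal_N$ has real divergence
$2\int\chi(x)K_N(x,x)\,dv$. By the divergence theorem,
$$\int\chi(x)K_N(x,x)\,dv=\Re\,\E'\int\tilde g\,\overline{T_\chi s}\,dv,
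\qquad\tilde g=g(s)-q\theta\beta_q\chi|s|^{2q-2}s .$$
Pointwise, we have
$$\Re\,\tilde g\bar s\ge\tfrac12(1-\theta)\beta_q|s|^{2q}-C,\qquad
|\tilde g(x)|\,|s(y)|\le C\big(1+|s(x)|^{2q}+|s(y)|^{2q}\big).$$
By (\ref{comm}), replacing $T_\chi s$ with $\chi s$ changes the integral
by at most $C\ep\int\chi(1+|s|^{2q})dv$. Thus
$$\left(\tfrac12(1-\theta)\beta_q-C\ep\right)\E'\int\chi|s|^{2q}dv
\le C\int\chi\,dv ,$$
and we take $\ep$ small.
\end{proof}

\begin{cor}\label{local}
For each $0<\theta<1$,
$$\E_{\mu_N}\exp\Big(\theta\beta_qq^{-m}\sup_{B(x,1)}|s|^{2q}\Big)\le
C_\theta .$$
\end{cor}

\begin{proof}
In a normal chart $|f|^{2q}$ is subharmonic, and
$\int_{\C^m}e^{-q|z|^2}dv=q^{-m}$. Hence there is $R$ such that
$\int_{B(y,R)}|s|^{2q}dv\ge\sqrt\theta\,q^{-m}|s(y)|^{2q}$ for all $y$,
all $s$ and all large $N$. Apply Lemma \ref{expmoment} with $\sqrt\theta$
in place of $\theta$ and with
$\chi=\min(1,e^{-\ep(\rho(x,\cdot)-R-1)})$.
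\end{proof}

\section{Scaling limits: Proof of Theorem \ref{universal}}

Convexity is not used until \S\ref{s-decay}.

\subsection{Gibbs states}

Let $\tcal$ be the space of finite linear combinations of coherent states.
For $u\in\tcal$, put
$$W(s,u)=\int\big(V(s+u)-V(s)\big)\,dv .$$
A {\it Gibbs state\/} is a probability measure on $\hcal_N$ or $\fcal$
such that $\sup_x\E e^{|s(x)|}<\infty$ and
\begin{equation}\label{G}
\E\,A(s)=\E\left[A(s+u)\,e^{-W(s,u)}\right]
\quad\mbox{for all $u\in\tcal$ and all Borel $A\ge0$}.
\end{equation}
By (\ref{submean}), each moment of $\sup_{B(x,1)}|s|$ is then bounded
uniformly in $x$. In the flat model $s$ therefore has polynomial growth
almost surely, and $W$ is well defined. The constants below may depend on
$\sup_x\E e^{|s(x)|}$. The measures $\mu_N$ are Gibbs states, and this
supremum is bounded in $N$ by Corollary \ref{local}.

Let $E$ be the span of $K_{z_1},\dots,K_{z_n}$. Write $s=s^\perp+u$, where
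$u\in E$ and $s^\perp$ vanishes at $z_1,\dots,z_n$. If $\mu$ is a Gibbs
state, then (\ref{G}) says that $e^{W(s^\perp,u)}d\mu$ is invariant under
translation by $E$. Consequently,
\begin{equation}\label{DLR}
\mbox{given $s^\perp$, the density of $u$ on $E$ is proportional to
$e^{-W(s^\perp,u)}$.}
\end{equation}

\begin{lem}\label{limits}
The laws of $s_N^{x_N}$ are tight, and every limit point is a Gibbs state
on $\fcal$.
\end{lem}

\begin{proof}
Tightness and the exponential moment bound follow from Corollary
\ref{local} and Montel's theorem. Pass to a subsequence with limit $\mu$,
and let $u\in\tcal$. By (K2) and (K3) there are $u_N\in\hcal_N$ with
$u_N^{x_N}\to u$ and $|u_N|\le Ce^{-\la\rho(x_N,\cdot)}$. The integrand of
$W(s_N,u_N)$ is bounded by $C(1+|s_N|)^{2q-1}e^{-\la\rho(x_N,\cdot)}$. So
the contribution from outside $B(x_N,R)$ tends to $0$ in mean as
$R\to\infty$, uniformly in $N$. Hence $(s_N^{x_N},W(s_N,u_N))$ converges
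in law to $(s,W(s,u))$.

Let $A\ge0$ be a bounded continuous function of the restriction of $s$ to
a ball. Fatou's lemma, applied to (\ref{G}) for $\mu_N$, gives
$$\E_\mu A(s)\ge\E_\mu\left[A(s+u)e^{-W(s,u)}\right].$$
This is an inequality between measures, so it holds for all Borel
$A\ge0$. Apply it with $-u$ in place of $u$ to the function
$A(s+u)e^{-W(s,u)}$. Since $W(s-u,u)=-W(s,-u)$, the reverse inequality
follows.
\end{proof}

\subsection{Division by a random section}

\begin{lem}\label{division}
Let $s$ be distributed according to a Gibbs state, and fix a point $x$.
\begin{enumerate}
\item[a)] $Prob\{|s(x)|\le\delta\}\le C\delta$.
\item[b)] There is a random variable $Y_x$, with $\E Y_x^n\le C_n$ for
every $n$, such that all holomorphic sections $w$ satisfy
$$|w(x)|^2\le Y_x\int_{B(x,2)}|s|^{2q-2}|w|^2\,dv .$$
\end{enumerate}
\end{lem}

\begin{proof}
We use rescaled coordinates $z$ centered at $x$. Fix $k$ distinct points
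$z_1=0,z_2,\dots,z_k$ of the ball $|z|<\frac14$. By (K3), the Gram matrix
of their coherent states has a bounded inverse. For $c\in\C^k$ put
$u_c=\sum c_iK_{z_i}$, and let
$$\Omega=\{s:\ |s(z_i)|\le\delta\mbox{ for }1\le i\le k\}.$$
For fixed $s$, the set of $c$ with $s-u_c\in\Omega$ has volume
$O(\delta^{2k})$. For $|c|\le1$ we have $W(s,u_c)\le\Xi|c|$, where
$$\Xi=1+C\int(1+|s|)^{2q-1}e^{-\la\rho(x,\cdot)}dv$$
has bounded moments of all orders. By (\ref{G}),
$$C\delta^{2k}\ge\int_{|c|\le1}\E\,1_\Omega(s-u_c)\,dc
=\E\Big[1_\Omega(s)\int_{|c|\le1}e^{-W(s,u_c)}dc\Big]
\ge C^{-1}\E\big[1_\Omega\,\Xi^{-2k}\big].$$
The Cauchy-Schwarz inequality now gives
\begin{equation}\label{small}
Prob\,(\Omega)\le C_k\delta^k .
\end{equation}
The case $k=1$ is (a).

Let $F$ and $H$ be the holomorphic functions that represent $s$ and $w$.
On $|z|\le2$, their moduli are comparable to $|s|$ and $|w|$. Put
$F^*_r=\max_{|z|\le r}|F|$. All moments of $F_2^*$ are bounded, and by
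(\ref{small}) so are all moments of $1/F^*_{1/4}$.

Choose $z_0$ with $|z_0|\le\frac14$ and $|F(z_0)|=F^*_{1/4}$. The function
$\log(F_2^*/|F|)$ is nonnegative and superharmonic on
$|z-z_0|\le\frac54$, and this ball contains $D=\{|z|<1\}$. With
$b=(5/4)^{2m}$, we obtain
$$\avg_D\log(F^*_2/|F|)\le b\log(F^*_2/F^*_{1/4}).$$
By subharmonicity of $\log|H|$ and Jensen's inequality,
\begin{align*}
|H(0)|^2&\le\exp\avg_D\log|H|^2\\
&\le\exp\big(-(2q-2)\avg_D\log|F|\big)\ \avg_D\big(|F|^{2q-2}|H|^2\big).
\end{align*}
So (b) holds with $Y_x=C\big((F_2^*)^{b-1}(F^*_{1/4})^{-b}\big)^{2q-2}$.
\end{proof}

\subsection{Coupling of Gibbs states}

Let $\mu$ and $\nu$ be Gibbs states on the same space. Let $A$ be a smooth
real function of the values $s(x_1),\dots,s(x_k)$, with
$\|A\|_{\ccal^1}\le1$. Let $\nu_A$ be the probability measure proportional
to $(2+A)\,\nu$. We allow $k=0$, in which case $\nu_A=\nu$. Constants may
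depend on $k$.

\begin{lem}\label{coupling}
There is a coupling $(s,s')$ of $\mu$ and $\nu_A$ such that $w=s-s'$ and
$G=g(s)-g(s')$ satisfy, at every point $x$,
\begin{equation}\label{balance}
\left|\Re\,\E\big[\overline{w(x)}\;\Pi G(x)\big]\right|\le
C\sum_{l=1}^ke^{-\la\rho(x,x_l)} .
\end{equation}
\end{lem}

\begin{proof}
Let $z_1,z_2,\dots$ be a dense sequence, and let $E$ be the span of
$K_{z_1},\dots,K_{z_n}$. Sample $s$ and $s'$ independently, and freeze
$s^\perp$ and $s'^\perp$. By (\ref{DLR}), the two components in $E$ have
densities proportional to $e^{-\Phi}$ and $e^{-\Phi'}$, where
$$\Phi(u)=W(s^\perp,u),\qquad
\Phi'(u)=W(s'^\perp,u)-\log\big(2+A(s'^\perp+u)\big).$$
Let them evolve by the equations
$$du_t=-\nabla\Phi(u_t)\,dt+\sqrt2\,dB_t,\qquad
du'_t=-\nabla\Phi'(u'_t)\,dt+\sqrt2\,dB_t ,$$
with one Brownian motion $B_t$ on the real Euclidean space $E$. As a
function of $u$, $W$ is a polynomial whose leading part
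$\beta_q\int|u|^{2q}dv$ is positive for $u\neq0$. So the diffusions do not
explode, and they preserve the two densities. Thus $s_t=s^\perp+u_t$ and
$s'_t=s'^\perp+u'_t$ have laws $\mu$ and $\nu_A$ for every $t$.

The noise cancels in $w_t=s_t-s_t'$. For $i\le n$, the value of
$\nabla\Phi$ at $z_i$ is
$\langle\nabla\Phi,K_{z_i}\rangle=2\,\Pi(g(s))(z_i)$. Therefore
$$\frac d{dt}\,w_t(z_i)=-2\,\Pi G_t(z_i)+
O\Big(\sum_l|K(x_l,z_i)|\Big).$$
Multiply by $\overline{w_t(z_i)}$, take real parts and expectations, and
average over $0\le t\le n$. The left side becomes $O(1/n)$, because
$\E|w_t(z_i)|^2$ is bounded. So the time-averaged law of $(s_t,s'_t)$ is a
coupling that satisfies (\ref{balance}) at $z_1,\dots,z_n$, up to an error
$O(1/n)$.

Now take a weak limit point of these couplings as $n\to\infty$. The
marginals are fixed and have bounded moments. Hence the integral defining
$\Pi G$ can be truncated to a ball with an error that is uniformly small
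in mean square, and the expectations converge. The limit satisfies
(\ref{balance}) at each $z_i$, and so everywhere by continuity.
\end{proof}

\subsection{Uniqueness and decay of correlations}\label{s-decay}

\begin{prop}\label{decay}
Consider a convex ensemble and the coupling of Lemma \ref{coupling}. If
$k=0$, then $s=s'$ almost surely. If $k\ge1$, then for every $n$ and every
point $y$,
$$\E|w(y)|\le C_n(1+r)^{-n},\qquad r=\min_l\rho(y,x_l).$$
\end{prop}

\begin{proof}
For $a,b\in\C$ and $\tau,\tau'\in\R$,
$$\Re\,(\tau a-\tau'b)\overline{(a-b)}=
\tfrac12(\tau+\tau')|a-b|^2+\tfrac12(\tau-\tau')(|a|^2-|b|^2).$$
We take $\tau=P'(|a|^2)$ and $\tau'=P'(|b|^2)$. Since the coefficients of
$P$ are nonnegative, the last term is nonnegative, and we find
\begin{equation}\label{monotone}
\Re\,G\bar w\ge\tfrac12q\beta_q\,|s|^{2q-2}|w|^2 .
\end{equation}
Let $\chi=e^{-\ep\rho(y,\cdot)}$, and put
$$I=\E\int\chi\,|s|^{2q-2}|w|^2dv,\qquad
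e(x)=\int_{B(x,2)}|s|^{2q-2}|w|^2dv .$$
Then $I<\infty$, $\E\,e(y)\le CI$ and $\int\chi\,\E e\,dv\le CI$.

Integrate (\ref{balance}) against $\chi$. Since
$\chi(x)\le e^{-\ep r}e^{\ep\rho(x,x_l)}$, we obtain
$$\Re\,\E\int G\,\overline{T_\chi w}\,dv\le Ce^{-\ep r},$$
where $r=\infty$ if $k=0$. By (\ref{monotone}) and (\ref{comm}),
\begin{multline}\label{energy}
I\le Ce^{-\ep r}\\+C\ep\iint e^{-\la\rho(x,x')/2}\min(\chi(x),\chi(x'))\,
\E\big[|G(x)||w(x')|\big]\,dv(x)\,dv(x').
\end{multline}
We have $|G|\le C(1+|s|+|s'|)^{2q-2}|w|$. Lemma \ref{division}(b)
therefore gives
$$|G(x)||w(x')|\le\Xi\,\big(e(x)+e(x')\big),$$
where $\Xi$ has moments of all orders bounded uniformly in $x,x'$. The
same is true of $e(x)$. By H\"older's inequality, for every $n\ge2$,
$$\E\big[\Xi\,e(x)\big]\le\big(\E[\Xi^ne(x)]\big)^{1/n}
\big(\E\,e(x)\big)^{1-1/n}\le C_n\big(\E\,e(x)\big)^{1-1/n}.$$
We insert this in (\ref{energy}) and apply H\"older's inequality for the
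measure $\chi\,dv$. The result is
$$I\le Ce^{-\ep r}+C_n\,\ep\,I^{1-1/n}\Big(\int\chi\,dv\Big)^{1/n}.$$
By (\ref{submean}), this implies
$$I\le Ce^{-\ep r}+C_n\,\ep^{n-2m}.$$
Finally, $(\E|w(y)|)^2\le\E Y_y\cdot\E\,e(y)\le CI$. If $k=0$, take $n>2m$
and let $\ep\to0$. If $k\ge1$ and $r$ is large, take $\ep=r^{-1/2}$ and
recall that $n$ is arbitrary. For bounded $r$ the assertion follows from
the moment bounds.
\end{proof}

\begin{cor}\label{cov}
In a convex ensemble there is exactly one Gibbs state $\mu_P$ on $\fcal$.
Let $A$ and $B$ be smooth real functions of the values of $s$ on two sets,
each of at most $k$ points, at distance $r$ from one another. Then, for
$\mu_N$ and for $\mu_P$,
$$|\Cov(A,B)|\le C_{k,n}\|A\|_{\ccal^1}\|B\|_{\ccal^1}(1+r)^{-n}
\qquad\mbox{for every }n.$$
\end{cor}

\begin{proof}
Existence is Lemma \ref{limits}, and uniqueness is the case $k=0$ of
Proposition \ref{decay}. For the estimate, we may assume
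$\|A\|_{\ccal^1}\le1$. With $\nu=\mu$ we have
$\Cov(A,B)=\E_\mu(2+A)\cdot\E[B(s')-B(s)]$, and Proposition \ref{decay}
applies.
\end{proof}

\subsection{Conclusion of the proof}

By Lemma \ref{limits} and Corollary \ref{cov}, the law of $s_N^{x_N}$
converges to $\mu_P$. The limit is almost surely not the zero function, by
Lemma \ref{division}(a). The zero current depends continuously on a
nonzero holomorphic function, so (a) follows. The Heisenberg group and
$U(m)$ preserve $\tcal$ and $W$, so they take Gibbs states to Gibbs
states. Uniqueness gives (b).

For (c), suppose that the two zero divisors have the same law. We can then
couple $s\sim\mu_P$ and $\tilde s\sim\mu_{\tilde P}$ so that they have the
same divisor. The function $H=\log|\tilde s/s|$ is harmonic on $\C^m$, and
$\E|H(z)|\le C$ by Lemma \ref{division}(a). The interior gradient estimate
on $B(z,R)$ gives $\E|\nabla H(z)|\le C/R$ for all $R$. Hence
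$\tilde s=\gamma s$ for a random constant $\gamma$.

By Corollary \ref{cov} and truncation, the averages of $|s|^2$ and
$|\tilde s|^2$ over large balls converge in probability to positive
constants. So $|\gamma|$ is deterministic. Both laws are invariant under
phases, and therefore $\tilde s$ has the law of $|\gamma|s$.

Thus $\mu_{\tilde P}$ is a Gibbs state both for $\tilde P(t)$ and for
$P(t/|\gamma|^2)$. By (\ref{G}), the two corresponding functions
$\tau\mapsto W(\tilde s,\tau K_0)$, which are polynomials in $\tau\in\R$,
agree almost surely. If $\tilde P(t)-P(t/|\gamma|^2)$ had a nonzero
leading term $bt^j$, their difference would have the leading term
$b\,\tau^{2j}\int|K_0|^{2j}dv$. So $\tilde P(t)=P(t/|\gamma|^2)$. \qed

\section{Fluctuations of zeros: Proof of Theorem \ref{clt}}

For a continuous real function $\psi$ on $M$, put
$\Lambda_\psi=\int\psi\log|s_N|\,dv_N$. By the Poincar\'e-Lelong formula,
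$$\int_{Z_{s_N}}\phi=\frac N\pi\int_M\omega\wedge\phi+N^{-m}\Lambda_\psi .$$
We estimate the cumulants of $\Lambda_\psi$. The passage from decay of
correlations to normality through cumulants is classical; it was used for
Gaussian zeros in \cite{NS}.

\subsection{Estimate of the cumulants}

\begin{lem}\label{cumulant}
For all $k\ge2$ and $n$, the joint cumulant of
$\log|s(x_1)|,\dots,\log|s(x_k)|$ under $\mu_N$ or $\mu_P$ is at most
$C_{k,n}(1+\max_{i,j}\rho(x_i,x_j))^{-n}$ in absolute value.
\end{lem}

\begin{proof}
By Lemma \ref{division}(a), all moments of $\log|s(x)|$ are bounded. For
$R\ge1$, choose a smooth function $\ell_R(t)$ that equals $\log t$ on
$[1/R,R]$, is constant on $[0,1/(2R)]$ and on $[2R,\infty)$, and satisfies
$0\le\ell_R'(t)\le1/t$. The event $|s(x)|\notin[1/R,R]$ has probability
$O(1/R)$. Hence
$$\E\big|\log|s(x)|-\ell_R(|s(x)|)\big|^k\le C_kR^{-1/2}.$$
A product of at most $k$ factors $\ell_R(|s(x_i)|)$ has $\ccal^1$ norm
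$O(R^2)$. So if $J$ and $J'$ index two groups of the points at distance at
least $r$, Corollary \ref{cov} gives
$$\Big|\Cov\Big(\prod_{i\in J}\log|s(x_i)|,\prod_{i\in J'}\log|s(x_i)|
\Big)\Big|\le C_{k,n}\left(R^4(1+r)^{-n}+R^{-1/2k}\right).$$
Take $R=(1+r)^{n/5}$. Since $n$ is arbitrary, this covariance decays
faster than any power of $r$.

Any $k$ points can be divided into two nonempty groups whose distance is
at least $1/k$ times the diameter of the whole set. The cumulant is a
polynomial in the mixed moments, and it vanishes when these moments factor
across the two groups. The lemma follows.
\end{proof}

By integrating this bound, we see that the $k$-th cumulant of
$\Lambda_\psi$ is $O(N^m)$. So the cumulants of $N^{-m/2}\Lambda_\psi$ of
order $k\ge3$ tend to $0$.

\subsection{The variance}

We have
$$N^{-m}\Var\Lambda_\psi=\int_M\psi(x)\int_M\psi(y)
\Cov\big(\log|s_N(x)|,\log|s_N(y)|\big)\,dv_N(y)\,dv_1(x).$$
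If $y$ has coordinates $z/\sqrt N$ at $x$, the covariance converges to
$\Cov_{\mu_P}(\log|s(0)|,\log|s(z)|)$, by Theorem \ref{universal} and the
moment bounds. Lemma \ref{cumulant} controls the contribution of large
$\rho(x,y)$ uniformly, and shows that the integral defining $\sigma_P^2$
converges absolutely. Therefore
\begin{equation}\label{var}
N^{-m}\Var\Lambda_\psi\ \longrightarrow\ \sigma_P^2\int_M\psi^2dv_1 .
\end{equation}
The method of moments now gives the normal limit.

It remains to bound $\sigma_P^2$ from below. Write
$\dot A(s)=\frac d{dt}A(e^ts)|_{t=0}$. The substitution $s\mapsto e^ts$ in
(\ref{gibbs}) gives $\E\dot A=\E[A\,(\dot S_N-2d_N)]$. We take $A=1$,
$A=\dot S_N$ and $A=\Lambda_1$ in turn:
$$\E\dot S_N=2d_N,\qquad
\Var\dot S_N=\E\ddot S_N\le2q\,\E\dot S_N=4qd_N,$$
$$\Cov(\Lambda_1,\dot S_N)=v_N(M).$$
The inequality uses $\beta_j\ge0$. Hence
$\Var\Lambda_1\ge v_N(M)^2/(4qd_N)$, and (\ref{var}) with $\psi=1$ yields
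$\sigma_P^2\ge\frac1{4q}$. \qed

\section{$\lcal^\infty$ and $\lcal^p$ norms: Proof of Theorem \ref{norms}}

Cover $M$ by unit balls $B_1,\dots,B_n$ whose centers form a maximal
$1$-separated set. Then $n$ is comparable to $N^m$, and the doubled balls
have bounded overlap.

\subsection{The sup norm}

By Corollary \ref{local}, for each $\theta<1$,
\begin{equation}\label{tail}
\mu_N\{\|s\|_\infty>t\}\le C_\theta N^m\exp(-\theta\beta_qq^{-m}t^{2q}).
\end{equation}
This gives the upper bound in (\ref{sup}). With the Borel-Cantelli lemma,
it also gives $\|s_N\|_\infty=O((\log N)^{1/2q})$ almost surely.

For the lower bound we cannot use decay of correlations, since the
ensemble need not be convex. Instead we insert a peak. Fix $0<\delta<1$,
and choose $0<\eta<\frac13$ with $(1+3\eta)^{2q}(1-\delta)<1-\delta/2$.
Put
$$T^{2q}=(1-\delta)\frac{mq^m}{\beta_q}\log N,\qquad T'=(1+3\eta)T,\qquad
\Omega=\{\|s\|_\infty\le T\}.$$
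By (K2) we can find at least $c_\eta N^m$ points $y_i$ with
$|K_N(y_i,y_j)|\le\eta/2$ for $i\ne j$. Let
$$\Omega_i=\Big\{s\in\Omega:\ \int(1+|s|)^{2q-1}|K_{y_i}|\,dv\le\sqrt T
\Big\}.$$
Markov's inequality gives $\mu_N(\Omega_i)\ge\mu_N(\Omega)-CT^{-1/2}$. On
$\Omega_i$ we have $|s(y_i)|\le\sqrt T$, by the reproducing formula.

For large $N$, a section in $\Omega_i+T'K_{y_i}$ has modulus greater than
$(1+2\eta)T$ at $y_i$, and at most $(1+\eta)T$ at each other $y_j$. So
these sets are disjoint.

Each monomial of $V(s+u)-V(s)-\beta_q|u|^{2q}$ has degree between $1$ and
$2q-1$ in $(u,\bar u)$. Also $\int|K_{y_i}|^{2q}dv\to q^{-m}$, by (K2) and
(K3). For $s\in\Omega_i$ and large $N$, it follows that
$$W(s,T'K_{y_i})\le\beta_q(q^{-m}+o(1))\,T'^{2q}+CT^{2q-1/2}
\le(1-\delta/2)\,m\log N .$$
Consequently
$$1\ge\sum_i\mu_N(\Omega_i+T'K_{y_i})\ge
c_\eta N^{m\delta/2}\big(\mu_N(\Omega)-CT^{-1/2}\big).$$
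Thus $\mu_N(\Omega)\to0$, and (\ref{sup}) is proved.

\subsection{The $\lcal^p$ norms}

Let $X_i=\sup_{B_i}|s|^{2q}$. Given a nonempty set $J$ of indices, let
$\chi=e^{-\ep d}$, where $d$ is the distance to $\bigcup_{i\in J}B_i$.
Lemma \ref{expmoment} and (\ref{submean}) give
$$\E\exp\Big(c\sum_{i\in J}X_i\Big)\le e^{C|J|}.$$
There are at most $(en/j)^j$ sets $J$ of size $j$. Let $\tau>0$. Outside
an event of probability at most $\sum_{j\ge1}e^{-j-\tau}\le e^{-\tau}$, we
therefore have
$$c\sum_{i\in J}X_i\le\tau+\sum_{i=1}^{|J|}a_i\quad\mbox{for all }J,
\qquad a_i=C+1+\log(en/i).$$
This says that $(cX_i)$ is weakly majorized by
$(a_1+\tau,a_2,\dots,a_n)$. For $t=p/2q\ge1$ we conclude that
$$\|s\|_p^{2q}\le C\Big(\frac1n\sum_iX_i^t\Big)^{1/t}
\le C\big(t+\tau n^{-1/t}\big).$$
The choice $\tau=c\,r^{2q}N^{2qm/p}$, with $c$ small, gives (\ref{lp}).

If $\|s\|_{2q}\le c_0$ with $c_0$ small, then $S_N(2s)-S_N(s)\le d_N$. The
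map $s\mapsto2s$ has Jacobian $4^{d_N}$, so
$\mu_N\{\|s\|_{2q}\le c_0\}\le(e/4)^{d_N}$. By (\ref{lp}) with $p=4q$,
H\"older's inequality and the Borel-Cantelli lemma,
$\liminf\|s_N\|_2>0$ almost surely. With (\ref{tail}), this proves the
almost sure bound.

In a convex ensemble, $\E|s_N(x)|^p\to\E_{\mu_P}|s(0)|^p$ by Theorem
\ref{universal}. For $x\neq y$, Corollary \ref{cov} and truncation give
$\Cov(|s_N(x)|^p,|s_N(y)|^p)\to0$. The last assertion follows by bounded
convergence and Chebyshev's inequality. \qed

\section{Riemann surfaces: Proof of Theorem \ref{nocrystal}}

By Lemma \ref{limits}, it suffices to prove the assertions for an
arbitrary Gibbs state $\mu$ of the flat model with $m=1$.

\subsection{Toeplitz vector fields}

For a real function $\phi$ of polynomial growth, let $X_\phi$ denote
differentiation along the vector field $s\mapsto iT_\phi s$. On the entire
function $F$, the operators $T_z$ and $T_{\bar z}$ act as $F\mapsto zF$
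and $F\mapsto F'$. So for an affine function $\ell(z)=c+2\Im(z\bar a)$,
\begin{equation}\label{affine}
iT_\ell\,s=\frac d{dt}\Big|_{t=0}e^{itc}U_{ta}s .
\end{equation}

By an {\it observable\/} we mean a polynomial in finitely many values
$s(z_j),\overline{s(z_j)}$, or the integral of such a polynomial against a
finite measure in the points $z_j$. Observables have finite moments of all
orders. For $\phi\in\ccal_c^\infty(\C)$, the derivative of the action
$$\xi_\phi=\int X_\phi\big[V(s(z))\big]\,dv(z)$$
is an observable. We claim that for every observable $A$,
\begin{equation}\label{ward}
\E\,X_\phi A=\E\,[A\,\xi_\phi].
\end{equation}
Indeed, $X_\phi=\int\phi(w)D_w\,dv(w)$, where $D_w$ is differentiation
along $s\mapsto is(w)K_w$. In the decomposition $s=s^\perp+s(w)K_w$, this
field rotates the second term and fixes the first. By (\ref{DLR}) and
integration by parts on circles,
$$\E\,D_wA=\E\Big[A\int D_w\big[V(s(z))\big]\,dv(z)\Big].$$
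Integrating in $w$ gives (\ref{ward}).

The next lemma reflects the fact that the action is invariant under all
the flows (\ref{affine}). Put
$[\phi]_j(z)=\sup_w|\nabla^j\phi(z+w)|\,e^{-|w|/2}$.

\begin{lem}\label{cost}
For real $\phi,\psi\in\ccal_c^\infty(\C)$,
$$|\E\,\xi_\phi\xi_\psi|\le
C\int\big([\phi]_3\,|\nabla\psi|+[\phi]_2\,[\psi]_2\big)\,dv .$$
\end{lem}

\begin{proof}
Let $s_z=U_{-z}s$. For real functions $f$ and $f'$, define
\begin{align*}
Q(s;f)&=X_f\big[V(s(0))\big]
=2\Re\Big(i\,\overline{g(s(0))}\int K(0,w)f(w)s(w)\,dv(w)\Big),\\
Q_2(s;f,f')&=X_{f'}Q(s;f).
\end{align*}
Put $\|f\|_*=\sup|f(w)|e^{-|w|}$. The Gaussian decay of $K$ and the moment
bounds give, uniformly in $z$,
\begin{equation}\label{Q}
\E|Q(s_z;f)|\le C\|f\|_*,\qquad
\E|Q_2(s_z;f,f')|\le C\|f\|_*\|f'\|_* .
\end{equation}

Write the first order Taylor expansion of $\phi$ at $z$ in the form
$$\phi(z+w)=\phi(z)+2\Im\big(w\,\overline{a_\phi(z)}\big)+\phi_z(w).$$
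The vector field $a_\phi=\frac12(\partial_2\phi,-\partial_1\phi)$ has
compact support and no divergence. We have
$U_{-z}T_\phi=T_{\phi(z+\cdot)}U_{-z}$. So if $A$ is invariant under
phases, (\ref{affine}) gives
\begin{equation}\label{taylor}
X_\phi\big[A(s_z)\big]=-a_\phi(z)\cdot\nabla_z\big[A(s_z)\big]
+(X_{\phi_z}A)(s_z).
\end{equation}
Take $A=V(s(0))$ and integrate in $z$. The first term on the right is a
divergence, and so
$$\xi_\phi=\int Q(s_z;\phi_z)\,dv(z).$$

Now apply $X_\psi$, using (\ref{taylor}) with $A=Q(\cdot\,;f)$ and then
setting $f=\phi_z$. The derivative $\nabla_z$ falls only on $s_z$. Since
$\int a_\psi\cdot\nabla_z[Q(s_z;\phi_z)]\,dv=0$, we may transfer it to
$\phi_z$:
$$X_\psi\xi_\phi=\int\Big(Q\big(s_z;a_\psi(z)\cdot\nabla_z\phi_z\big)
+Q_2(s_z;\phi_z,\psi_z)\Big)\,dv(z).$$
These calculations are valid for every $s$ of polynomial growth. By
Taylor's formula, $\|\phi_z\|_*\le C[\phi]_2(z)$ and
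$\|\nabla_z\phi_z\|_*\le C[\phi]_3(z)$. The lemma follows from (\ref{Q}),
since $\E\,\xi_\phi\xi_\psi=\E\,X_\psi\xi_\phi$ by (\ref{ward}).
\end{proof}

\subsection{Heisenberg invariance}

Fix an affine function $\ell$ and a cutoff $\eta\in\ccal_c^\infty(\C)$
equal to $1$ near $0$. Let $\phi^j(z)=\ell(z)\eta(2^{-j}z)$ and
$\xi_j=\xi_{\phi^j}$ for $j\ge1$. Then $\phi^j$ is supported in a disc of
radius $O(2^j)$, and $|\nabla^p\phi^j|\le C2^{j(1-p)}$ for $1\le p\le 3$.
For $i\le j$, Lemma \ref{cost} gives
$$|\E\,\xi_j\xi_i|\le C\,2^{2i}\big(2^{-2j}+2^{-j-i}\big)\le C\,2^{i-j}.$$
This is where we use $m=1$. It follows that $\frac1n\sum_{j\le n}\xi_j$
tends to $0$ in $\lcal^2(\mu)$.

Let $A$ be a polynomial in finitely many values of $s$ and $\bar s$. Then
$X_{\phi^j}A\to X_\ell A$ in $\lcal^1(\mu)$. By (\ref{ward}),
$$\E\,X_\ell A=\lim_{n\to\infty}\E\Big[A\cdot\frac1n\sum_{j\le n}\xi_j\Big]
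=0 .$$
The Heisenberg group preserves this class of polynomials. So by
(\ref{affine}), it preserves all joint moments of the values of $s$. These
moments determine $\mu$, because $\E e^{|s(z)|}<\infty$. Hence {\it every
Gibbs state is invariant under the Heisenberg group}.

\subsection{Covariance, zeros and Bragg peaks}

Write $s=Fe^{-|z|^2/2}$. By invariance, $\E|F(z)|^2$ is a constant
multiple of $e^{|z|^2}$. The function $\E\,F(z)\overline{F(w)}$ is
holomorphic in $(z,\bar w)$, so it is determined by its values on the
diagonal. This proves (a).

The counting measure of the zeros is
$Z_s=\frac1{2\pi}\Delta\log|s|+\frac1\pi$. The field $\log|s|$ is
stationary, and is square integrable by Lemma \ref{division}(a). So $Z_s$
has intensity $1/\pi$ and locally finite second moments. The variance
bound follows from the spectral argument for point processes with a
stationary potential (compare \cite{SWY}). The spectral measure $\tau$ of
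$Z_s$ is $|k|^4$ times a finite measure. It is also translation bounded,
as for any stationary point process with finite second moments. Hence
$\int|k|^{-3}d\tau<\infty$. The indicator function of a disc of radius $R$
has Fourier transform of modulus at most $CR^{1/2}|k|^{-3/2}$, and (b)
follows.

Finally, let $A$ be as in (c). Choose bounded Lipschitz functions $A_n$ of
finitely many values $|s(z_j)|$ with $A_n\to A$ in $\lcal^2(\mu)$. For any
radii $R_n$, the averages
$$\tilde A_n=\avg_{|a|\le R_n}\ e^{-ik\cdot a}A_n\circ U_a$$
also converge to $A$ in $\lcal^2(\mu)$. For $u\in\tcal$,
$$|\tilde A_n(s+u)-\tilde A_n(s)|\le C_nR_n^{-2}\int|u|\,dv ,$$
and we choose $R_n$ so that $C_nR_n^{-2}\to0$. Translation by $u$
preserves the null sets of $\mu$, by (\ref{G}). Therefore $A(s+u)=A(s)$
almost surely.

Put $B=A/|A|$, with $B=0$ where $A=0$. By what we have just shown, the
probability measure proportional to $(2+\Re B)\,\mu$ satisfies (\ref{G}).
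It is thus a Gibbs state, and so is invariant under every $U_a$. Choosing
$a$ with $e^{ik\cdot a}=-1$, we find $\Re B=0$. The same argument applied
to $iA$ gives $\Im B=0$. Hence $A=0$. \qed

\end{document}
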